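\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,textwidth=14.5cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Sticky spheres and the Kelvin problem\\ for weakly adhesive bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

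\begin{document}
\maketitle

\begin{abstract}
We consider clusters of bubbles in $\R^n$, $n\geq3$, in which a wall between two bubbles costs $2-\eps$ per unit area and a wall facing the exterior costs $1$. We solve the Kelvin problem for this energy exactly in dimensions $3$, $4$, $8$ and $24$, for every $\eps$ below a dimensional constant. The optimal foams consist of truncated balls, arranged in close-packed hexagonal layers in $\R^3$ and on the $D_4$, $E_8$ and Leech lattices in the other cases. For fixed $\eps$, a minimizing cluster of $N$ equal volumes is locally close to such a foam around all but $O(N^{1-1/n})$ of its bubbles. For fixed $N$ we prove a sticky-sphere limit, find the selection rule at the next order, and determine the minimizers exactly when the limit packing is stress-free.\\

{\footnotesize \emph{Keywords}: clusters, weighted perimeter, Kelvin problem, paired calibration, kissing number, crystallization.}
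\end{abstract}

\section{Introduction}

This paper is about the cheapest way to enclose many equal volumes in space when the bubbles adhere weakly to one another.

By an \emph{$N$-cluster} in $\R^n$ we mean a family $\E=(E_1,\dots,E_N)$ of disjoint sets of finite volume and perimeter, called its \emph{chambers}. We write $E_0$ for the exterior and $\Sigma_{ij}$ for the interface between $E_i$ and $E_j$. The energy is
\begin{equation}\label{eq:P}
P_\eps(\E)=\sum_{i=1}^N\Ha(\Sigma_{i0})+(2-\eps)\sum_{1\leq i<j\leq N}\Ha(\Sigma_{ij}),
\end{equation}
to be minimized with prescribed volumes. For $\eps=1$ this is the total area of a cluster of soap bubbles. For smaller $\eps>0$ it describes the drops of an adhesive emulsion, whose contact angle $\theta$ is given by
\[
\cos\theta=1-\frac\eps2 .
\]

In dimension $n\geq3$ minimizers have been identified only for few bubbles. The double bubble was settled in \cite{HMRR02} for $n=3$ and $\eps=1$, and by Lawlor \cite{Law14} for all dimensions and weights. For $\eps=1$, Milman and Neeman \cite{MN22} treated further small values of $N$, and the whole range $N\leq n+1$ has recently been announced, see for instance \cite{Pre26}. At the opposite end is Kelvin's problem, which asks for the least energy per bubble when the volumes are equal and $N\to\infty$. In the plane, for $\eps=1$, the answer is Hales' honeycomb theorem \cite{Hal01}, of which \cite{CDM25} gives a quantitative version. In higher dimension there are good candidates \cite{WP94} and results within restricted classes of cells \cite{CN26,NS26}, but to our knowledge no solution is available for any $\eps\in(0,2)$.

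The regime of small $\eps$ was introduced by Del Nin \cite{Del18}. He proved that in the plane, for fixed $N$ and $\eps\to0$, minimizers converge to packings of disks with the largest weighted number of contacts. He asked whether this remains true in higher dimension, where the regularity theory on which his proof rests is missing. He also suggested that ties are broken by the number of paths of length two in the contact graph. His motivation, which came from \cite{CMG13}, was the opposite order of limits, with $\eps$ fixed and $N$ large.\\

{\bf Problem} Let $n\geq3$ and let $\eps>0$ be small but fixed. Find the least energy per bubble and the structures that attain it, and describe the minimizing $N$-clusters.\\

The candidates are as follows. Let $\omega_n$ be the volume of the unit ball and let
\[
\beta=\frac{\omega_{n-1}}{\omega_n}\int_{\cos\theta}^1(1-t^2)^{\frac{n-1}2}\,dt
\]
be the fraction of it that lies in a cap of angular radius $\theta$. Thus $\beta$ is of order $\eps^{(n+1)/2}$. For $k\beta<1$ put
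\begin{equation}\label{eq:Ik}
R_k=(1-k\beta)^{-1/n},\qquad I_k=n\omega_n(1-k\beta)^{1/n}.
\end{equation}
Let $\tau=\tau_n$ be the kissing number of $\R^n$. We call a nonempty packing of congruent balls \emph{full} if every ball touches $\tau$ others. In $\R^3$ the full packings are the close-packed stackings of hexagonal layers, such as the face-centered cubic and the hexagonal close packing \cite{Hal12}. In dimensions $4$, $8$, $24$ they are the $D_4$, $E_8$ and Leech lattice packings (Lemma \ref{lemma:full}). In these four dimensions, take a full packing of balls of radius $R_\tau\cos\theta$ with set of centers $\X$, and define
\[
K_x=B(x,R_\tau)\cap(\text{Voronoi cell of }x),\qquad x\in\X.
\]
For small $\eps$ each $K_x$ is a ball with $\tau$ disjoint caps removed, and its volume is $\omega_n$. We call $(K_x)_{x\in\X}$ a \emph{close-packed foam}. In $\R^3$ these equilibria are familiar in the physics of emulsions \cite{PAM80}.

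A \emph{periodic foam} is a family of disjoint sets $E_i$ of finite perimeter and volume $\omega_n$ that is permuted, with finitely many orbits, by a lattice of translations of rank $n$. The lattice is arbitrary and the chambers need not fill space. The \emph{mean energy} is the average over the orbits of $P(E_i)-\frac\eps2\sum_{j\neq 0,i}\Ha(\Sigma_{ij})$. Our main result is the following.

\begin{theorem}[Kelvin problem]\label{thm:kelvin}
For every $n\geq3$ there are $\eps_n,c_n,C_n>0$ such that the following holds for $0<\eps\leq\eps_n$.
\begin{enumerate}[label=(\roman*)]
\item For every $N$, every $N$-cluster with chambers of volume $\omega_n$ satisfies
\[
P_\eps(\E)\geq N I_\tau+c_n\,\eps^{\frac{n+1}2}N^{1-\frac1n}.
\]
\item If $n\in\{3,4,8,24\}$, then for every $N$ there is such a cluster with
\[
P_\eps(\E)\leq N I_\tau+C_n\,\eps^{\frac{n+1}2}N^{1-\frac1n}.
\]
\item If $n\in\{3,4,8,24\}$, then every periodic foam has mean energy at least $I_\tau$, with equality if and only if it is a close-packed foam.
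\end{enumerate}
\end{theorem}

\begin{remark}
For bubbles of unit volume in $\R^3$ and $0<\eps\leq\eps_3$, the least energy per bubble is therefore exactly
\[
(36\pi)^{1/3}\Big(1-\frac94\eps^2+\frac38\eps^3\Big)^{1/3},
\]
and all stackings attain it. The competitors are not assumed to be connected, convex, congruent or regular.
\end{remark}

The lower bound is stable, and this gives crystallization of large clusters at fixed $\eps$. We say that a chamber $E_i$ is \emph{$(L,\gamma)$-crystalline} if there are a close-packed foam $(K_x)_{x\in\X}$ and $x_0\in\X$ such that $|E_i\sd K_{x_0}|\leq\gamma$, and for every $x\in\X\cap B(x_0,L)$ some chamber $E_j$ satisfies $|E_j\sd K_x|\leq\gamma$.

\begin{theorem}[Crystallization]\label{thm:crystal}
Let $n\in\{3,4,8,24\}$, $0<\eps\leq\eps_n$ and $L,\gamma>0$. There is $C=C(n,\eps,L,\gamma)$ such that, in any $N$-cluster with chambers of volume $\omega_n$, at most $C\,(P_\eps(\E)-NI_\tau)$ chambers fail to be $(L,\gamma)$-crystalline. For a minimizer this number is $O(N^{1-1/n})$.
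\end{theorem}

We now turn to fixed $N$, and denote minimizers by $\overline{\E_\eps}$. The next theorem answers Del Nin's question in $\R^3$ for all volumes, and in every dimension $n\geq 3$ for equal volumes. It also proves, for $n\geq3$, the selection rule that he proposed in the plane.

\begin{theorem}[Sticky-sphere limit]\label{thm:sticky}
Fix $n\geq3$ and volumes $\omega_n\rho_1^n,\dots,\omega_n\rho_N^n$. Assume that $n=3$ or that all $\rho_i$ equal $1$.
\begin{enumerate}[label=(\roman*)]
\item Every sequence of minimizers $\overline{\E_\eps}$ with $\eps\to0$ has a subsequence that converges, after translations, to a packing of balls of radii $\rho_i$. Among all such packings, the limit maximizes the sum over the touching pairs of $\big(\frac{2\rho_i\rho_j}{\rho_i+\rho_j}\big)^{n-1}$.
\item Let all $\rho_i$ equal $1$, so that the limit has the largest possible number $\mathsf c$ of contacts. Among packings with $\mathsf c$ contacts, it also has the largest number $\mathsf p$ of paths of length two in the contact graph. Moreover
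\[
P_\eps(\overline{\E_\eps})=\omega_n\Big(nN-2\mathsf c\,\beta-\frac{n-1}{n}(\mathsf c+\mathsf p)\,\beta^2\Big)+o(\beta^2).
\]
\end{enumerate}
\end{theorem}

Often the minimizers themselves can be written down. A packing with centers $z_i$ and contact graph $G$ is \emph{stress-free} if the map $(x_i)_i\mapsto(|x_i-x_j|)_{ij\in G}$ is a submersion at $(z_i)_i$. A \emph{glued cluster} is obtained from balls that cross at the angle $2\theta$ by dividing each lens with a spherical or flat wall (Definition \ref{def:glued}).

\begin{theorem}[Exact minimizers]\label{thm:structure}
Fix $n\geq3$ and arbitrary volumes. If a sequence of minimizers $\overline{\E_\eps}$ with $\eps\to0$ converges to a stress-free packing with contact graph $G$, then eventually $\overline{\E_\eps}$ is a glued cluster with graph $G$.

In the following cases of equal volumes, the minimizer for small $\eps$ is a glued cluster and is unique up to isometries and relabeling:
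\begin{itemize}[label=\raisebox{0.25ex}{\tiny$\bullet$}]
\item $n+2$ bubbles in $\R^n$, whose centers form two simplices with a common facet;
\item six bubbles in $\R^3$, whose centers form a chain of three tetrahedra around a common edge.
\end{itemize}
\end{theorem}

All four theorems come from one lower bound, Proposition \ref{prop:key}, which has no error term and holds in a range of $\eps$ independent of $N$. It has two ingredients. The first is a paired calibration, in the spirit of Lawlor and Morgan \cite{LM94}, for the contact between two bubbles. It is invariant under translations along the line of centers, so it assigns the same gain to a contact whether the bubbles are pressed together or pulled apart. The second is an inequality of Fuglede type \cite{Fug89} that uses only the part of the boundary away from the contacts (Proposition \ref{prop:isop}). Both apply to sets of finite perimeter, and no regularity theory is used. The passage from kissing configurations to crystalline order is classical for particle systems, see for instance \cite{FT15}.

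The article is organized as follows. Section \ref{sec:prelim} contains notation and facts about packings. In Section \ref{sec:first} we confine nearly round chambers between concentric balls. In Section \ref{sec:exact} we develop the two ingredients (Subsections \ref{subsec:contact} and \ref{subsec:isop}), combine them into the lower bound (Subsection \ref{subsec:lower}), construct competitors (Subsection \ref{subsec:recovery}) and prove the theorems (Subsection \ref{subsec:proofs}). Section \ref{sec:remarks} discusses what remains open.

\section{Notation and preliminary results}\label{sec:prelim}

\paragraph{\thesection.1 Definitions}
Throughout, $n\geq3$. We write $B_t=B(0,t)$ and $\Sp=\partial B_1$, and identify sets that differ by a Lebesgue null set. For sets of finite perimeter we follow \cite{Mag12}: $\partial^*E$ is the reduced boundary, $\nu$ the outer normal, and $\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j$. Up to $\Ha$-null sets, $\partial^*E_i$ is the disjoint union of the $\Sigma_{ij}$ with $j\neq i$, and the two outer normals on $\Sigma_{ij}$ are opposite. Hence
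\begin{equation}\label{eq:rewrite}
P_\eps(\E)=\sum_{i\geq1}P(E_i)-\eps\sum_{1\leq i<j}\Ha(\Sigma_{ij})=\Big(1-\frac\eps2\Big)\sum_{i\geq1}P(E_i)+\frac\eps2P(E_0).
\end{equation}
Clusters converge if their chambers converge in $L^1$. For the existence of minimizers see \cite{Alm76,Mor98}. Surface integrals are taken with respect to $\Ha$. For a graph $G$ we write $ij\in G$ or $j\sim i$ for an unordered edge, and $k_i$ for the degree of $i$.

We need the stability of the isoperimetric inequality \cite{FMP08} only in qualitative form.

\begin{theorem}\label{thm:stability}
For every $\eta>0$ there is $\lambda>0$ such that, if $|E|=\omega_n$ and $P(E)\leq(1+\lambda)n\omega_n$, then $|E\sd B(z,1)|\leq\eta$ for some $z$.
\end{theorem}

\paragraph{\thesection.2 Kissing configurations and full packings}
A \emph{kissing configuration} is a subset of $\Sp$ with mutual angles at least $60^\circ$, and $\tau_n$ is its largest possible cardinality.

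\begin{theorem}\label{thm:kissing}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\tau_3=12$ \cite{SW53}, $\tau_4=24$ \cite{Mus08}, $\tau_8=240$ and $\tau_{24}=196560$ \cite{Lev79,OS79}. These values are attained by the minimal vectors of the face-centered cubic, $D_4$, $E_8$ and Leech lattices.
\item The optimal kissing configuration is unique up to isometry for $n=8,24$ \cite{BS81} and for $n=4$ \cite{LLM24}.
\item Every full packing in $\R^3$ is a close-packed stacking of hexagonal layers \cite{Hal12,BSz15}.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) serve only to identify the optimal foams. The value of the least energy depends on (i) alone.

\begin{lemma}\label{lemma:full}
No congruent ball can be added to a full packing. If $n=4,8,24$, the centers of a full packing form a set similar to $D_4$, $E_8$ or the Leech lattice.
\end{lemma}

\begin{proof}
Let $\X$ be the set of centers and $\ell$ the diameter of the balls. Suppose that $\dist(p,\X)\geq\ell$, and let $x\in\X$ be nearest to $p$. By the definition of $\tau$, some neighbor $x'$ of $x$ is such that $x'-x$ and $p-x$ make an angle less than $60^\circ$. Then $|p-x'|<|p-x|$, which is absurd.

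Let $n=4,8,24$. The vectors from $x\in\X$ to its neighbors are the minimal vectors of a copy $\Gamma_x$ of the lattice in question, and they generate it. It suffices to show that $\Gamma_{x'}=\Gamma_x$ for every neighbor $x'=x+e$. Indeed $\X$ then contains $x+\Gamma_x$, and the first assertion gives equality.

Let $\Gamma'$ be generated by $e$ and by the minimal vectors $f\in\Gamma_x$ at $60^\circ$ from $e$. Each $x+f$ is a neighbor of $x'$, so $\Gamma'\subset\Gamma_{x'}$. We use the standard coordinates of \cite[Chapter 4]{CS99}, recalling that the automorphism groups are transitive on minimal vectors. For $D_4$ and $E_8$ take $e=(1,1,0,\dots,0)$. The vectors $f$ with integer entries generate $D_n$, and for $E_8$ there is also $f=(\frac12,\dots,\frac12)$. So $\Gamma'=\Gamma_x$, and $\Gamma_{x'}=\Gamma_x$ because the covolumes agree.

For the Leech lattice, normalized to be unimodular, take $\sqrt8\,e=(4,4,0^{22})$. The vectors $\sqrt8\,f$ include $(4,0,\pm4,0^{21})$ and $(0,4,\pm4,0^{21})$, with $\pm4$ in any of the last $22$ places; these generate $4D_{24}$. They include the vectors $(2^8,0^{16})$ supported on the $77$ octads through the first two places, and these octads span a subcode of index two in the Golay code. They also include vectors with odd entries. Thus $\Gamma'$ has index at most two in $\Gamma_x$, which forces $\Gamma'=\{f\in\Gamma_x:f\cdot e\text{ is even}\}$. The integral lattice $\Gamma_{x'}$ lies in the dual of $\Gamma'$, which is $\Gamma_x\cup(\Gamma_x+e/2)$. Choose a minimal vector $h\in\Gamma_{x'}$ with $h\cdot e=-1$. If $h\notin\Gamma_x$, then $h+e/2$ is a minimal vector of $\Gamma_x$, and the points $x+h+e/2$ and $x'+h$ of $\X$ are only $|e|/2$ apart. So $h\in\Gamma_x$, and $\Gamma_{x'}$ contains $\Gamma'+\mathbb Zh=\Gamma_x$.
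\end{proof}

In all these packings, the distance between two centers that are not neighbors is at least $\sqrt{3/2}$ times the diameter. The description of $K_x$ as a ball with $\tau$ disjoint caps removed is therefore valid for $\theta<30^\circ$.

\section{First order analysis: localization near balls}\label{sec:first}

From now on the reference radii $\rho_i$ lie in a fixed interval $[1,\bar\rho]$. We first improve closeness to balls in $L^1$ to uniform closeness, by the truncation argument of Almgren (compare \cite[Chapter 29]{Mag12}). The volumes change, but the energy saved will pay for this. The constants do not depend on $N$.

\begin{lemma}[Localization]\label{lemma:localization}
For every $\delta\in(0,\frac12)$ there is $\eta=\eta(n,\delta)>0$ with the following property. If $\eps\leq\frac12$ and the cluster $\E$ satisfies $|E_i\sd B(z_i,\rho_i)|\leq\eta$ for all $i$, then there is a cluster $\F=(F_1,\dots,F_N)$ with
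\begin{gather}
B(z_i,\rho_i-\delta)\subset F_i\subset B(z_i,\rho_i+\delta),\label{eq:sandwich}\\
P_\eps(\F)+2n\sum_{i=1}^N|E_i\sd F_i|\leq P_\eps(\E).\label{eq:saving}
\end{gather}
\end{lemma}

\begin{proof}
Two of the balls $B(z_i,\rho_i)$ overlap in volume at most $2\eta$. So for small $\eta$ the balls $B(z_i,\rho_i-\delta/2)$ are disjoint. We use two operations.
\begin{enumerate}[label=(\alph*)]
\item For $t\in(\rho_i,\rho_i+\delta)$, give $E_i\setminus B(z_i,t)$ to the exterior. Let $A(t)$ be the volume of this set and $p(t)$ the perimeter of $E_i$ outside $B(z_i,t)$.
\item For $t\in(\rho_i-\delta,\rho_i-\delta/2)$, give $B(z_i,t)\setminus E_i$ to $E_i$, removing it from the other chambers. Let $A(t)$ be the volume of this set and $p(t)$ the perimeter of $E_i$ inside $B(z_i,t)$.
\end{enumerate}
We perform (a) for each $i$ in turn, and then (b) for each $i$ in turn. No operation increases the function $A$ of a later one, so always $A\leq\eta$. If $A$ vanishes somewhere in the interval, we skip the operation.

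Otherwise, for a.e.\ $t$ the operation saves at least $(1-\eps)p(t)$ on old interfaces, and it creates new ones of area $|A'(t)|$ and weight at most $2$. The isoperimetric inequality gives $p+|A'|\geq cA^{1-1/n}$ with $c=n\omega_n^{1/n}$. The net saving is thus at least $\frac c2A^{1-1/n}-\frac52|A'|$. For small $\eta$ we have $|A'|\leq\frac c{10}A^{1-1/n}$ on a set of $t$ of positive measure, since otherwise the monotone function $A^{1/n}\leq\eta^{1/n}$ would vary by at least $c\delta/(20n)$. For such $t$ the saving is at least $\frac c4A^{1-1/n}\geq4nA$, while the chambers change by a total volume of at most $2A$. Summing over the operations gives \eqref{eq:saving}, and \eqref{eq:sandwich} holds by construction.
\end{proof}

\section{Exact analysis: calibration and close packing}\label{sec:exact}

In this section all radii belong to $[\frac12,2\bar\rho]$, and $\eps$ is smaller than a constant depending only on $n$ and $\bar\rho$.

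\subsection{Calibration of a single contact}\label{subsec:contact}

Fix a unit vector $e$ and write points as $y+te$ with $y\perp e$. Given two radii $r,s$, set
\[
d=d(r,s)=\sqrt{r^2+s^2+2rs\cos2\theta},\qquad a=\frac{rs\sin2\theta}{d},\qquad \kappa=\frac{1/r-1/s}{2\cos\theta}.
\]
The spheres $\partial B(0,r)$ and $\partial B(de,s)$ cross where $|y|=a$, and
\begin{equation}\label{eq:angles}
\arcsin(a/r)+\arcsin(a/s)=2\theta .
\end{equation}
Let $f(y)=\sqrt{r^2-|y|^2}$. Let $h=h_{r,s}$ be the continuous function that equals $f$ for $|y|\geq a$ and whose graph over $\{|y|<a\}$ has upward normal
\[
\mathbf n(y)=\kappa y+\sqrt{1-\kappa^2|y|^2}\,e .
\]
This spherical or flat piece of the graph is the \emph{wall} $W$. Since $-1/s<\kappa<1/r$, it divides the lens $B(0,r)\cap B(de,s)$ in two. The part to be removed from the first ball is the \emph{dent} $T=\{|y|<a,\ h(y)\leq t<f(y)\}$, whose volume we call $v(r,s)$. Exchanging the two balls gives the same wall, that is,
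\begin{equation}\label{eq:match}
h_{r,s}+h_{s,r}=d(r,s)\qquad\text{for }|y|\leq a.
\end{equation}

We extend the outer normals of the two spheres so that they do not depend on $t$:
\[
V^+=\frac yr+\sqrt{1-\frac{|y|^2}{r^2}}\;e,\qquad V^-=\frac ys-\sqrt{1-\frac{|y|^2}{s^2}}\;e .
\]
Their divergences are the constants $(n-1)/r$ and $(n-1)/s$. Define
\[
\psi(y)=\sqrt{1-\frac{|y|^2}{r^2}}+\sqrt{1-\frac{|y|^2}{s^2}}-2\cos\theta\sqrt{1-\kappa^2|y|^2}\qquad\text{for }|y|\leq a,
\]
and $\psi=0$ elsewhere. Finally put
\[
Y^\pm=V^\pm\mp\frac\psi2\,e,\qquad g(r,s)=\int_{e^\perp}\psi\,dy.
\]
Both $\psi$ and $g$ are symmetric in $r,s$. The number $g(r,s)$ will be the gain from one contact.

\begin{lemma}[Calibration]\label{lemma:calibration}
The function $\psi$ is Lipschitz. Wherever the fields are defined:
\begin{enumerate}[label=(\roman*)]
\item $|Y^\pm|\leq1$, with equality exactly for $|y|\geq a$, where $Y^\pm=V^\pm$;
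\item $|Y^+-Y^-|\leq2\cos\theta$, with equality exactly for $|y|\leq a$, where $Y^+-Y^-=2\cos\theta\,\mathbf n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|V^+-V^-|=2\cos\big(\frac12\arcsin\frac{|y|}r+\frac12\arcsin\frac{|y|}s\big)$. This is strictly decreasing in $|y|$, and by \eqref{eq:angles} it equals $2\cos\theta$ at $|y|=a$. By the definitions,
\begin{equation}\label{eq:difference}
V^+-V^-=2\cos\theta\,\mathbf n+\psi e\qquad\text{for }|y|\leq a .
\end{equation}
This proves (ii). The vectors $V^+-V^-$ and $2\cos\theta\,\mathbf n$ have the same horizontal part and positive vertical parts. Comparing their lengths, $\psi>0$ for $|y|<a$ and $\psi=0$ for $|y|=a$. Since $\psi=O(\eps)$, the correction shortens the vertical parts of $V^\pm$, and (i) follows.
\end{proof}

\begin{lemma}\label{lemma:g}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\partial_rg(r,s)=(n-1)\,v(r,s)/r^2$.
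\item The $C^1$ norm of $v$ and the $C^2$ norm of $g$ on $[\frac12,2\bar\rho]^2$ are $O(\beta)$, and
\[
g(r,s)=\frac{2\omega_{n-1}}{n+1}\Big(\frac{2rs}{r+s}\Big)^{n-1}\eps^{\frac{n+1}2}\,(1+O(\eps)).
\]
\item $g(r,s)\leq\omega_n\beta\,(r^{n-1}+s^{n-1})$, with equality if $r=s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\psi$ vanishes for $|y|=a$, we may differentiate under the integral. For $|y|<a$,
\begin{equation}\label{eq:dpsi}
r^2\partial_r\psi=\frac{|y|^2}{\sqrt{r^2-|y|^2}}-\frac{\kappa|y|^2}{\sqrt{1-\kappa^2|y|^2}}=-y\cdot\nabla(f-h).
\end{equation}
Integration by parts gives (i).

Rescaling $y$ by $a$ in the integral of \eqref{eq:dpsi} shows that $\theta^{-n-1}v$ is a smooth function of $(\theta,r,s)$ up to $\theta=0$. With $H=2rs/(r+s)$ we have $a^2=H^2\eps(1+O(\eps))$, and $\psi=\eps-|y|^2/H^2+O(\eps^2)$ for $|y|\leq a$. These facts and (i) give (ii).

For (iii) let $r\geq s$, so that $0\leq-\kappa\leq1/s-1/r$. By \eqref{eq:dpsi} and its analogue for $s$,
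\[
(\partial_r-\partial_s)\psi\leq\frac{|y|^2}{\sqrt{1-|y|^2/s^2}}\Big[\frac1{r^3}-\frac1{s^3}+\Big(\frac1{r^2}+\frac1{s^2}\Big)\Big(\frac1s-\frac1r\Big)\Big].
\]
The bracket equals $(s-r)/(rs)^2\leq0$. Hence $g(r,s)\leq g(\bar r,\bar r)$ for $\bar r=(r+s)/2$. Directly from the definition, $g(\bar r,\bar r)=2\omega_n\beta\,\bar r^{\,n-1}$. We conclude by convexity of the power.
\end{proof}

\begin{definition}\label{def:glued}
Let $G$ be a graph, and assign to each vertex a center $x_i$ and a radius $r_i$. For $j\sim i$ let $T_{ij}$ and $W_{ij}$ be the dent and the wall constructed with origin $x_i$, axis $e_{ij}=(x_j-x_i)/|x_j-x_i|$ and radii $(r_i,r_j)$. Assume that for each $i$ the dents $T_{ij}$ have disjoint closures. The sets
\[
K_i=B(x_i,r_i)\setminus\bigcup_{j\sim i}T_{ij}
\]
are called \emph{dented balls}. They form a \emph{glued cluster with graph $G$} if they are disjoint and $|x_i-x_j|=d(r_i,r_j)$ for all $ij\in G$.
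\end{definition}

Let $S_i=\partial K_i\cap\partial B(x_i,r_i)$. For a finite graph, and whatever the distances between the centers, we claim that
\begin{equation}\label{eq:dented}
\sum_i\Big(\Ha(S_i)+\cos\theta\sum_{j\sim i}\Ha(W_{ij})\Big)=\sum_i\Big(\omega_nr_i^{n-1}+\frac{n-1}{r_i}|K_i|\Big)-\sum_{ij\in G}g(r_i,r_j).
\end{equation}
This is clear if there are no edges. For each edge, apply the divergence theorem in the model of two balls to $V^+$ on one dent and to $V^-$ on the other. By \eqref{eq:difference}, the two spherical caps that are removed have total area
\[
2\cos\theta\,\Ha(W)+g(r,s)+\frac{n-1}{r}v(r,s)+\frac{n-1}{s}v(s,r),
\]
and \eqref{eq:dented} follows.

Given volumes $m_i=\omega_n\rho_i^n$, we are led to the following function of $\mathbf r=(r_1,\dots,r_N)$:
\begin{equation}\label{eq:Phi}
\Phi_G(\mathbf r)=\sum_{i=1}^N\Big(\omega_nr_i^{n-1}+\frac{n-1}{r_i}m_i\Big)-\sum_{ij\in G}g(r_i,r_j).
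\end{equation}
By \eqref{eq:dented}, a glued cluster with volumes $m_i$ has energy $\Phi_G(\mathbf r)$. We will show that every cluster of nearly round chambers has energy at least $\Phi_G(\mathbf r)$ for suitable $G$ and $\mathbf r$.

\subsection{A quantitative isoperimetric inequality away from the contacts}\label{subsec:isop}

We now consider a single set close to $B_1$. Write $\xi=x/|x|$ and $q=|x|-1$, and regard functions on $\Sp$ as functions of $x$ through $\xi$. Fix $\alpha\in(0,1)$ and points $p_1,\dots,p_k\in\Sp$ at mutual geodesic distance at least $\alpha$; the case $k=0$ is allowed. In this subsection $C$ depends only on $n$ and $\alpha$.

Let $U_j(t)\subset\Sp$ be the open cap of center $p_j$ and radius $t$. For a parameter $0<\sigma<\alpha/(10n)$ put
\[
\Omega=\Sp\setminus\bigcup_jU_j(\sigma).
\]
Let $\chi_j=\chi(\dist(\cdot,p_j)/\sigma)$, where $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Given unit vectors $e_j$ with $|e_j-p_j|\leq\sigma/10$, let $V_j$ be the field $V^+$ with $r=1$ and axis $e_j$. On the shell $\{|q|\leq\sigma\}$ define
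\begin{equation}\label{eq:X}
X=\xi+\sum_j\chi_j\,(V_j-\xi).
\end{equation}
On the support of $\chi_j$ we have $|V_j-\xi|\leq C\sigma|q|$ and $|\nabla\chi_j|\leq C/\sigma$. Also $\dv V_j=n-1$ and $\dv\xi=(n-1)/(1+q)$. Therefore
\begin{equation}\label{eq:Xbounds}
|X|\leq1,\qquad|X-\xi|\leq C\sigma|q|,\qquad|\dv X-(n-1)|\leq w\,|q|,
\end{equation}
where, for a suitable constant $C_*\geq n$ independent of $\sigma$,
\[
w=\begin{cases}0&\text{on the caps }U_j(\sigma),\\ C_*&\text{on the annuli }U_j(3\sigma)\setminus U_j(\sigma),\\ n&\text{elsewhere on }\Sp.\end{cases}
\]
Note that $w$ does not depend on the axes $e_j$. To a set $F$ with $B_{1-\sigma}\subset F\subset B_{1+\sigma}$ we associate the function
\[
u(\xi)=\int_0^\infty(1_F-1_{B_1})(t\xi)\,dt .
\]
We call $F$ \emph{balanced} if $\int_\Sp wu=0$ and $\int_\Sp wu\,\xi=0$.

\begin{proposition}\label{prop:isop}
If $\sigma$ is small enough in terms of $n$ and $\alpha$, the following holds. Let $F$ be a balanced set of finite perimeter with $B_{1-\sigma}\subset F\subset B_{1+\sigma}$, and put
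\[
D=\int_{\partial^*F\cap\{\xi\in\Omega\}}(1-X\cdot\nu).
\]
Then
\begin{equation}\label{eq:fuglede}
\int_{F\sd B_1}w\,|q|\,dx\leq\frac34D,
\end{equation}
and consequently
\begin{equation}\label{eq:flux}
\int_{\partial^*F}X\cdot\nu\geq\omega_n+(n-1)|F|-\frac34D.
\end{equation}
\end{proposition}

\begin{proof}
Since $X=\xi$ on $\Sp$, the divergence theorem and \eqref{eq:Xbounds} give
\[
\int_{\partial^*F}X\cdot\nu-n\omega_n=\int(1_F-1_{B_1})\dv X\,dx\geq(n-1)(|F|-\omega_n)-\int_{F\sd B_1}w|q|\,dx .
\]
So it is enough to prove \eqref{eq:fuglede}. Set
\[
\Sigma=\partial^*F\cap\{\xi\in\Omega\},\qquad D_0=\int_\Sigma(1-\xi\cdot\nu)=\frac12\int_\Sigma|\nu-\xi|^2,\qquad Q=\int_\Sp wu^2 .
\]
The proof has four steps:
\begin{enumerate}[label=(\roman*)]
\item There is a tangent field $Z$ on $\Sp$, vanishing outside $\Omega$, such that $\dv_\Sp Z=wu$ in the sense of distributions, $\|Z\|_\infty\leq C\sigma$ and $\|Z\|_2^2\leq(\frac12+C\sqrt\sigma)Q$.
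\item $Q\leq(1+C\sqrt\sigma)D_0$.
\item $\int_{F\sd B_1}w|q|\,dx\leq(\frac12+C\sqrt\sigma)D_0$ and $\int_\Sigma q^2\leq CD_0$.
\item $D_0\leq(1+C\sigma)D$.
\end{enumerate}
For small $\sigma$, (iii) and (iv) give \eqref{eq:fuglede}.

$\mathrm{(i)}$ Since $\Sp$ has dimension at least two, the H\"older and Sobolev inequalities give
\begin{equation}\label{eq:hardy}
\int_\Sp\frac{\phi^2}{\dist(\cdot,p_j)}\leq C\|\phi\|_{H^1}^2,\qquad\text{hence}\qquad\int_{U_j(3\sigma)}\phi^2\leq C\sigma\|\phi\|^2_{H^1},
\end{equation}
for all $\phi\in H^1(\Sp)$. Let $\varphi$ be the solution of $\Delta_\Sp\varphi=wu$ with zero mean. As $F$ is balanced, $\varphi$ exists and is orthogonal to the spherical harmonics of degree $0$ and $1$. The next eigenvalue of $-\Delta_\Sp$ is $2n$, so
\[
\int_\Sp w\varphi^2\leq n\|\varphi\|_2^2+C\sigma\|\varphi\|_{H^1}^2\leq\Big(\frac12+C\sigma\Big)\|\nabla\varphi\|_2^2 .
\]
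Combining this with $\|\nabla\varphi\|_2^2=-\int wu\varphi\leq Q^{1/2}(\int w\varphi^2)^{1/2}$, we get
\[
\|\nabla\varphi\|_2^2\leq\Big(\frac12+C\sigma\Big)Q.
\]
By elliptic estimates on $\Sp$ we also have $\varphi\in C^1$, $\|\nabla\varphi\|_\infty\leq C\|wu\|_\infty\leq C\sigma$ and $\|\varphi\|^2_{H^2}\leq CQ$.

It remains to remove $\nabla\varphi$ from the caps without changing its divergence. Identify tangent fields with $(n-2)$-forms by contraction with the volume form of $\Sp$, and let $\varpi$ correspond to $\nabla\varphi$. In $U_j(\sigma)$ the function $\varphi$ is harmonic, so $\varpi$ is smooth and closed there. In geodesic polar coordinates $(t,\vartheta)$ about $p_j$, define the Lipschitz map $\Psi_j:\Sp\to\overline{U_j(\sigma)}$ by
\[
\Psi_j(t,\vartheta)=\big(\min\{t,(2\sigma-t)_+\},\vartheta\big).
\]
The form $\Psi_j^*\varpi$ is weakly closed. To see this, multiply the radial coordinate of $\Psi_j$ by a factor less than $1$, so that the image lies in the open cap, and let the factor tend to $1$. The corresponding field $Z_j$ is thus divergence free. It equals $\nabla\varphi$ on $U_j(\sigma)$, it vanishes outside $U_j(2\sigma)$ because $n-2\geq1$, and $\|Z_j\|_\infty\leq\|\nabla\varphi\|_\infty$.

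Consider a point of $U_j(2\sigma)\setminus U_j(\sigma)$ whose image is at distance $t$ from $p_j$. There the differential of $\Psi_j$ has singular values $1$ and $b=\sin t/\sin(2\sigma-t)\leq1$, the latter with multiplicity $n-2$. So the Jacobian is $b^{n-2}$, and the pull-back multiplies norms of $(n-2)$-forms by at most $b^{n-3}$. Since $b^{n-4}\leq b^{-1}\leq C\sigma/t$, a change of variables and \eqref{eq:hardy} for $\phi=|\nabla\varphi|$ give
\[
\|Z_j\|_2^2\leq\int_{U_j(\sigma)}(1+b^{n-4})|\nabla\varphi|^2\leq C\sigma\|\varphi\|_{H^2}^2\leq C\sigma Q .
\]
The field $Z=\nabla\varphi-\sum_jZ_j$ has the required properties.

$\mathrm{(ii)}$ Suppose first that $Z$ is smooth. The field $|x|^{2-n}Z(\xi)$ is orthogonal to $\xi$ and has divergence $|x|^{1-n}\dv_\Sp Z$. The field $|x|^{1-n}|Z(\xi)|^2\xi$ is divergence free. Applying the divergence theorem to each of them between $\Sp$ and $\partial^*F$, we find
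\[
\int_\Sp u\,\dv_\Sp Z=\int_\Sigma|x|^{2-n}Z\cdot(\nu-\xi),\qquad\int_\Sigma|x|^{1-n}|Z|^2\,\xi\cdot\nu=\|Z\|_2^2 .
\]
The second identity gives $\int_\Sigma|x|^{1-n}|Z|^2\leq\|Z\|_2^2+C\|Z\|_\infty^2D_0$. By the first identity and the Cauchy--Schwarz inequality,
\[
\Big(\int_\Sp u\,\dv_\Sp Z\Big)^2\leq(1+C\sigma)\,2D_0\,\big(\|Z\|_2^2+C\|Z\|_\infty^2D_0\big).
\]
This inequality extends to the field of step (i), by averaging it over rotations close to the identity with a smooth kernel. Indeed the two norms do not increase, the divergences converge in $L^2$, and the supports lie in neighborhoods that decrease to the closed set $\Omega$. We obtain
\[
Q^2\leq(1+C\sqrt\sigma)D_0Q+C\sigma^2D_0^2,
\]
which implies (ii).

$\mathrm{(iii)}$ We slice $F$ along rays, using \cite[Section 3.11]{AFP00} in polar coordinates. For a.e.\ $\xi$ the ray through $\xi$ meets $\partial^*F$ in an odd number $2J(\xi)+1$ of points. At these points it alternately leaves and enters $F$, and $\xi\cdot\nu<0$ at the $J(\xi)$ entries. The radial projection of $\partial^*F$ onto $\Sp$ has Jacobian $|x|^{1-n}|\xi\cdot\nu|$, so the area formula gives
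\[
\int_\Omega J=\int_\Sigma|x|^{1-n}(\xi\cdot\nu)_-\leq CD_0 .
\]
If $J(\xi)=0$, the slice of $F$ is the interval $(0,1+u(\xi))$. On the other rays we use $|q|\leq\sigma$. Therefore
\[
\int_{F\sd B_1}w|q|\,dx\leq(1+C\sigma)\frac Q2+C\sigma^2\int_\Omega J .
\]
Similarly, since $1\leq|\xi\cdot\nu|+(1-\xi\cdot\nu)$,
\[
\int_\Sigma q^2\leq C\int_\Omega(u^2+3\sigma^2J)+\sigma^2D_0 .
\]
Both claims now follow from (ii), because $w\geq1$ on $\Omega$.

$\mathrm{(iv)}$ As $|X|\leq1$, we have $|\nu-X|^2\leq2(1-X\cdot\nu)$. By \eqref{eq:Xbounds} and (iii),
\[
\sqrt{2D_0}\leq\|\nu-X\|_{L^2(\Sigma)}+\|X-\xi\|_{L^2(\Sigma)}\leq\sqrt{2D}+C\sigma\sqrt{D_0}.\qedhere
\]
\end{proof}

The balance condition can always be arranged by a small translation and dilation.

\begin{lemma}\label{lemma:fit}
Let $\sigma=\sigma(n,\alpha)$ be small. If $B_{1-\delta}\subset F\subset B_{1+\delta}$ and $\delta$ is small in terms of $n$ and $\alpha$, then $(F-x)/r$ is balanced for some $x,r$ with $|x|+|r-1|\leq C\delta$.
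\end{lemma}

\begin{proof}
The matrix $A=\int_\Sp w\,(1,\xi)\otimes(1,\xi)$ has inverse bounded by $C$, because $w\geq n$ outside a set of small measure. For $\mathbf b=(b_0,b)\in\R\times\R^n$ let $u_{\mathbf b}$ be the function associated to $(F-b)/(1+b_0)$. Comparison with the balls $B_{1\pm\delta}$ gives
\[
u_{\mathbf b}(\xi)=-b_0-b\cdot\xi+O(\delta+|\mathbf b|^2).
\]
So the continuous map $\mathbf b\mapsto\mathbf b+A^{-1}\int_\Sp wu_{\mathbf b}\,(1,\xi)$ sends a ball of radius $C\delta$ into itself. A fixed point, which exists by Brouwer's theorem, gives the claim.
\end{proof}

\subsection{The lower bound for \texorpdfstring{$N$}{N} bubbles}\label{subsec:lower}

Consider a finite or countable family of disjoint sets $F_i$ of finite perimeter that satisfy \eqref{eq:sandwich}. Then $|z_i-z_j|\geq\rho_i+\rho_j-2\delta$ for $i\neq j$, so the family is locally finite. Let $G$ be a graph such that
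\begin{equation}\label{eq:graph}
|z_i-z_j|\leq\rho_i+\rho_j+2\delta\ \text{ if }ij\in G,\qquad|z_i-z_j|\geq\rho_i+\rho_j+2\delta\ \text{ if }ij\notin G .
\end{equation}
For small $\delta$ and fixed $i$, the directions $p_{ij}=(z_j-z_i)/|z_j-z_i|$ with $j\sim i$ make angles at least $\alpha=1/(1+\bar\rho)$ with each other. We fix $\sigma=\sigma(n,\alpha)$ as in the previous subsection. From now on $\delta\leq\delta_0$ and $\eps\leq\eps_0$, where $\delta_0$ and $\eps_0$ depend only on $n,\bar\rho$ and are much smaller than $\sigma^2$.

By Lemma \ref{lemma:fit} there are $x_i$ and $r_i$ such that
\begin{equation}\label{eq:fitted}
|x_i-z_i|+|r_i-\rho_i|\leq M\delta,\qquad(F_i-x_i)/r_i\text{ is balanced for the points }(p_{ij})_{j\sim i},
\end{equation}
where $M=M(n,\bar\rho)$. We call the family, together with data satisfying \eqref{eq:sandwich}, \eqref{eq:graph} and \eqref{eq:fitted}, a \emph{fitted family}.

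The axes $e_{ij}=(x_j-x_i)/|x_j-x_i|$ are within $O(\delta)$ of $p_{ij}$. Let $X_i$ be the field \eqref{eq:X} built with the points $p_{ij}$ and the axes $e_{ij}$, evaluated at $(x-x_i)/r_i$. For $j\sim i$ write $x=x_i+y+te_{ij}$ with $y\perp e_{ij}$. Let $\psi_{ij}(x)$ equal $\psi(y)$, computed with radii $(r_i,r_j)$, if $t>0$, and $0$ otherwise. On the shell where $X_i$ is defined, which contains $\partial^*F_i$, consider the Lipschitz field
\[
Y_i=X_i-\frac12\sum_{j\sim i}\psi_{ij}\,e_{ij}.
\]

We call the open cones with vertex $x_i$, direction $p_{ij}$ and half-angle $\sigma$ the \emph{contact cones} of $F_i$. Within the shell, $\psi_{ij}$ is supported in the corresponding contact cone. By \eqref{eq:sandwich}, the interface $\Sigma_{ij}$ between $F_i$ and $F_j$ is negligible if $ij\notin G$. If $ij\in G$, it lies within $O(\sqrt\delta)$ of $z_i+\rho_ip_{ij}$, hence in the corresponding contact cones of both $F_i$ and $F_j$.

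The coordinate $y$ is the same when measured from $x_i$ and from $x_j$, and $Y^\pm$ do not depend on $t$. So on $\Sigma_{ij}$ we have $Y_i=Y^+$ and $Y_j=Y^-$, \emph{whatever the distance between $x_i$ and $x_j$}. Let $\nu_i$ be the outer normal of $F_i$. By Lemma \ref{lemma:calibration} and \eqref{eq:Xbounds}, the measure
\begin{equation}\label{eq:mu}
\mu=\sum_i(1-Y_i\cdot\nu_i)\,\Ha|_{\Sigma_{i0}}+\sum_{ij\in G}\big(2\cos\theta-(Y_i-Y_j)\cdot\nu_i\big)\,\Ha|_{\Sigma_{ij}}
\end{equation}
is nonnegative. We call it the \emph{excess} of the fitted family.

\begin{proposition}[Lower bound]\label{prop:key}
Let $\delta\leq\delta_0$, $\eps\leq\eps_0$, and let $\eta=\eta(n,\delta)$ be as in Lemma \ref{lemma:localization}. Let $\E$ be an $N$-cluster with $|E_i|=\omega_n\rho_i^n$ and $|E_i\sd B(z_i,\rho_i)|\leq\eta$ for all $i$, and let $G$ satisfy \eqref{eq:graph}. Then there is a fitted family $(F_i)$ with these $z_i,\rho_i,G$ such that
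\begin{equation}\label{eq:key}
P_\eps(\E)\geq\Phi_G(\mathbf r)+\sum_{i=1}^N|E_i\sd F_i|+\frac14\mu(\R^n).
\end{equation}
\end{proposition}

\begin{proof}
Take the cluster $\F$ of Lemma \ref{lemma:localization} and fit it as above. Since $2-\eps=2\cos\theta$,
\[
P_\eps(\F)=\sum_i\int_{\partial^*F_i}Y_i\cdot\nu_i+\mu(\R^n).
\]
The field $\psi(y)e_{ij}$ is divergence free, and the disk $\{t=0,\ |y|\leq a\}$ lies inside $B(z_i,\rho_i-\delta)$. The divergence theorem on $F_i\cap\{t>0\}$ therefore gives
\[
\int_{\partial^*F_i}\psi_{ij}\,e_{ij}\cdot\nu_i=g(r_i,r_j).
\]
Let $D_i$ be the integral of $1-X_i\cdot\nu_i$ over the part of $\partial^*F_i$ outside the contact cones of $F_i$. This part faces the exterior and $Y_i=X_i$ on it, so $\sum_iD_i\leq\mu(\R^n)$. After rescaling, \eqref{eq:flux} reads
\[
\int_{\partial^*F_i}X_i\cdot\nu_i\geq\omega_nr_i^{n-1}+\frac{n-1}{r_i}|F_i|-\frac34D_i .
\]
Adding up,
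\[
P_\eps(\F)\geq\Phi_G(\mathbf r)-\sum_i\frac{n-1}{r_i}|E_i\sd F_i|+\frac14\mu(\R^n).
\]
Since $r_i\geq\frac12$, the conclusion follows from \eqref{eq:saving}.
\end{proof}

\begin{lemma}[Rigidity]\label{lemma:rigidity}
A finite or countable fitted family with zero excess is the glued cluster with graph $G$, centers $x_i$ and radii $r_i$.
\end{lemma}

\begin{proof}
We have $D_i=0$. By \eqref{eq:fuglede}, $F_i$ coincides with $B(x_i,r_i)$ outside its contact cones. Fix $j\sim i$, put $e=e_{ij}$ and $h=h_{r_i,r_j}$, and consider the half-cylinder
\[
\mathcal C=\{|y|<\tfrac32\sigma r_i,\ t>0\}.
\]
The sets $\partial^*F_i$ and $F_i\sd B(x_i,r_i)$ lie within $O(\delta)$ of $\partial B(x_i,r_i)$. In this thin region, $\mathcal C$ contains a neighborhood of the closed contact cone in direction $p_{ij}$, and $Y_i=Y^+$ on $\mathcal C$.

By Lemma \ref{lemma:calibration}, $\Ha$-a.e.\ point of $\partial^*F_i\cap\mathcal C$ is of one of two kinds. Either it lies in $\Sigma_{i0}$, with $|y|\geq a$ and $\nu_i=V^+$, or it lies in $\Sigma_{ij}$, with $|y|\leq a$ and $\nu_i=\mathbf n$. In both cases $\nu_i\cdot e>0$. The set $\partial^*F_i\cap\mathcal C\cap\{|y|=a\}$ is negligible, because $\nu_i$ is horizontal a.e.\ on it. Thus
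\[
\nu_i=(\nu_i\cdot e)\,(e-\nabla h(y))\qquad\text{a.e.\ on }\partial^*F_i\cap\mathcal C.
\]
Since $\nu_i\cdot e>0$, the set $F_i\cap\mathcal C$ is the subgraph of a function $\hat h(y)$, and the projection $x\mapsto y$ carries the measure $(\nu_i\cdot e)\Ha|_{\partial^*F_i\cap\mathcal C}$ to Lebesgue measure. For a smooth horizontal field $\zeta(y)$ with compact support in the base of $\mathcal C$ we get
\[
\int\hat h\,\dv\zeta\,dy=\int_{\partial^*F_i\cap\mathcal C}\zeta\cdot\nu_i=-\int\zeta\cdot\nabla h\,dy .
\]
So $\hat h-h$ is constant, and it vanishes near the rim of the base. This proves that $F_i$ is the dented ball $K_i$.

We have also seen that $\Sigma_{ij}=W_{ij}$ up to a negligible set. By symmetry $W_{ij}=W_{ji}$, and \eqref{eq:match} gives $|x_i-x_j|=d(r_i,r_j)$.
\end{proof}

\subsection{Sharpness of the lower bound for fixed \texorpdfstring{$N$}{N}}\label{subsec:recovery}

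In this subsection $N$ and the volumes are fixed and $\eps\to0$. By Lemma \ref{lemma:g}(ii), $\Phi_G$ is a $C^2$ perturbation of size $O(\beta)$ of a uniformly convex function with minimum at $(\rho_i)_i$. So it has a unique minimum point $\mathbf r^*$ in $\prod_i[\rho_i/2,2\rho_i]$, and $r_i^*=\rho_i+O(\beta)$. The minimum value $\Phi_G^*$ satisfies
\begin{equation}\label{eq:Phistar}
\Phi_G^*=\sum_in\omega_n\rho_i^{n-1}-\sum_{ij\in G}g(\rho_i,\rho_j)+O(\beta^2).
\end{equation}
By Lemma \ref{lemma:g}(i),
\[
\partial_{r_i}\Phi_G=\frac{n-1}{r_i^2}\Big(\omega_nr_i^n-\sum_{j\sim i}v(r_i,r_j)-m_i\Big).
\]
Hence dented balls with radii $\mathbf r^*$ have exactly the volumes $m_i$.

\begin{proposition}[Recovery sequence]\label{prop:recovery}
Let $G$ be the contact graph of a packing of balls $B(z_i,\rho_i)$. For small $\eps$ there are clusters $\E_\eps$ with volumes $m_i$ such that:
\begin{enumerate}[label=(\roman*)]
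\item $P_\eps(\E_\eps)=\Phi_G^*$ if the packing is stress-free;
\item $P_\eps(\E_\eps)\leq\Phi_G^*+o(\eps^2)$ in general;
\item $P_\eps(\E_\eps)\leq\Phi_G^*+o(\beta^2)$ if all $\rho_i$ equal $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i), $d(r_i^*,r_j^*)\to|z_i-z_j|$ for $ij\in G$. By the submersion theorem there are $x_i\to z_i$ with $|x_i-x_j|=d(r_i^*,r_j^*)$ on all edges. The corresponding dented balls form a glued cluster with the right volumes, and its energy is $\Phi_G^*$.

For the rest, put $\ell=\eps$ in case (ii) and $\ell=\beta$ in case (iii). Take dented balls $K_i$ with centers $x_i=z_i\cos\theta$ and radii in the box $|r_i-r_i^*|\leq\ell$. Since $d(r,s)=r+s+O(\eps)$ and $d(1,1)=2\cos\theta$, in both cases
\[
b_{ij}:=\tfrac12\big(|x_i-x_j|-d(r_i,r_j)\big)=O(\ell)\qquad\text{for }ij\in G.
\]
Let $\zeta(y)$ equal $1$ for $|y|\leq\eps^{1/3}$, equal $0$ for $|y|\geq\eps^{1/4}$, and be affine in $\log|y|$ in between. Since $n-1\geq2$, we have $\int|\nabla\zeta|^2dy\to0$.

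Near each contact, $K_i$ is the subgraph of $h_{r_i,r_j}$. Replace this function by $h_{r_i,r_j}+b_{ij}\zeta$, and call the resulting set $E_i$. By \eqref{eq:match}, corresponding walls now coincide. The sets $E_i$ are disjoint: over $\{|y|\leq\eps^{1/3}\}$ two neighbors form a translate of the model of Subsection \ref{subsec:contact}, and farther out their gap is at least $c\,\eps^{2/3}-O(\eps)>0$ for some $c>0$.

Uniformly in the box,
\[
|E_i|-m_i=\omega_n\big(r_i^n-(r_i^*)^n\big)+o(\ell).
\]
By the Poincar\'e--Miranda theorem we can choose $\mathbf r$ with $|E_i|=m_i$ for all $i$. Then $|\mathbf r-\mathbf r^*|=o(\ell)$, and so $\Phi_G(\mathbf r)=\Phi_G^*+o(\ell^2)$.

Where $\nabla\zeta\neq0$ we have $h_{r_i,r_j}=f=\sqrt{r_i^2-|y|^2}$. So each replacement leaves the area of the wall unchanged, and changes the remaining area by
\[
\int\Big(\sqrt{1+|\nabla(f+b_{ij}\zeta)|^2}-\sqrt{1+|\nabla f|^2}\Big)dy\leq\frac{n-1}{r_i}\int b_{ij}\zeta\,dy+\frac{b_{ij}^2}2\int|\nabla\zeta|^2dy .
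\]
Here we used that the graph of $f$ has mean curvature $(n-1)/r_i$. The first integral on the right is the change of volume, and the last term is $o(\ell^2)$. Together with \eqref{eq:dented} this gives $P_\eps(\E_\eps)\leq\Phi_G(\mathbf r)+o(\ell^2)$.
\end{proof}

\subsection{Proofs of the theorems}\label{subsec:proofs}

When all $\rho_i$ equal $1$, Lemma \ref{lemma:g}(iii) separates the variables in $\Phi_G$:
\begin{equation}\label{eq:separate}
\Phi_G(\mathbf r)\geq\sum_i\Phi^{(k_i)}(r_i),\qquad\Phi^{(k)}(r):=\omega_n\Big((1-k\beta)r^{n-1}+\frac{n-1}r\Big).
\end{equation}
The function $\Phi^{(k)}$ has the unique minimum point $R_k$, where its value is $I_k$.

\begin{proof}[Proof of Theorem \ref{thm:kelvin}(i) and (ii)]
We take $\bar\rho=1$ and fix the constants in the following order. In a fitted family, the directions $p_{ij}$ with $j\sim i$ make angles at least $60^\circ-O(\delta)$. By compactness we can fix $\delta\leq\delta_0$ so that no $\tau+1$ unit vectors are separated in this way. Then $k_i\leq\tau$. Moreover, if $k_i=\tau$, every unit vector is within $60^\circ$ of some $p_{ij}$. Next take $\eta=\eta(n,\delta)$, and $\lambda$ from Theorem \ref{thm:stability}. Finally choose $\eps_n\leq\eps_0$ so small that $\theta<30^\circ$ and $(1-\eps)(1+\lambda)\geq1+\lambda/2$ for $\eps\leq\eps_n$.

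Call a chamber \emph{good} if $P(E_i)\leq(1+\lambda)n\omega_n$, and \emph{bad} otherwise. Let $N_{\rm b}$ be the number of bad chambers and $\E'$ the cluster of good ones. By \eqref{eq:rewrite},
\[
P_\eps(\E)\geq P_\eps(\E')+(1-\eps)\sum_{i\text{ bad}}P(E_i)\geq P_\eps(\E')+\Big(1+\frac\lambda2\Big)n\omega_nN_{\rm b}.
\]
Apply Proposition \ref{prop:key} to $\E'$. By \eqref{eq:separate}, and since a point lies in at most two of the reduced boundaries,
\begin{equation}\label{eq:master}
P_\eps(\E)-NI_\tau\geq\frac\lambda2n\omega_nN_{\rm b}+\sum_{i\text{ good}}\Theta_i,
\end{equation}
where
\[
\Theta_i=(I_{k_i}-I_\tau)+\big(\Phi^{(k_i)}(r_i)-I_{k_i}\big)+|E_i\sd F_i|+\frac18\mu(\partial^*F_i).
\]
All four terms are nonnegative, and $I_k-I_\tau\geq\omega_n\beta(\tau-k)$ for $k\leq\tau$.

Let $\mathcal U$ be the union of the balls $B(z_i,3)$ over the good indices. If $k_i=\tau$, every point of $\partial B(z_i,3)$ is seen from $z_i$ within $60^\circ$ of a neighbor $z_j$, and so it lies in the open ball $B(z_j,3)$. Hence $\partial\mathcal U$ is covered by the spheres with $k_i<\tau$. The balls $B(z_i,1-\delta)$ are disjoint, so by the isoperimetric inequality for $\mathcal U$ there are at least $c\,(N-N_{\rm b})^{1-1/n}$ such indices, with $c=c(n)>0$. Since $N_{\rm b}+(N-N_{\rm b})^{1-1/n}\geq N^{1-1/n}$, (i) follows from \eqref{eq:master}.

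For (ii), consider a cell $K_x$ of a close-packed foam, with spherical part $S$ and flat faces $W_1,\dots,W_\tau$. The divergence theorem for the field $p\mapsto p-x$ gives
\begin{equation}\label{eq:cell}
\Ha(S)+\cos\theta\sum_j\Ha(W_j)=\frac{n\omega_n}{R_\tau}=I_\tau .
\end{equation}
Take the foam of one of the lattices in Theorem \ref{thm:kissing}(i). In lattice coordinates, select the first $N$ cells, in lexicographic order, of a cube of side $\lceil N^{1/n}\rceil$. This leaves $O(N^{1-1/n})$ faces exposed. Compared with \eqref{eq:cell}, each of them costs an additional $(1-\cos\theta)\Ha(W_j)=O(\eps^{(n+1)/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
We keep the notation of the previous proof. We claim that there is an integer $l=l(n,\eps,L,\gamma)$ such that a good chamber $E_i$ is $(L,\gamma)$-crystalline whenever
\begin{equation}\label{eq:locallysmall}
\Theta_j\leq1/l\qquad\text{for all good $j$ with }|z_j-z_i|\leq l.
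\end{equation}
The theorem follows from the claim. Indeed, by \eqref{eq:master}, the number of bad chambers and the number of $j$ with $\Theta_j>1/l$ are both at most a constant times $P_\eps(\E)-NI_\tau$. Each such $j$ violates \eqref{eq:locallysmall} for $O(l^n)$ indices $i$. The assertion on minimizers then comes from Theorem \ref{thm:kelvin}(ii).

Suppose that there is a counterexample for every $l$, and translate it so that $z_i=0$. The points $z_j$ are uniformly separated. After relabeling and passing to a subsequence, they converge locally, each $x_j$ converges, and the set of neighbors of each $j$ is eventually constant. By \eqref{eq:locallysmall}, eventually $k_j=\tau$, and $r_j\to R_\tau$. The sets $E_j$ have bounded perimeters and $|E_j\sd F_j|\to0$. So we may assume that $E_j$ and $F_j$ converge in $L^1$ to a set of finite perimeter. Conditions \eqref{eq:sandwich}, \eqref{eq:graph} and \eqref{eq:fitted} pass to the limit, which is therefore a fitted family.

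We show that its excess vanishes. Extend each $Y_j$ to $\R^n$ by multiplying it by a fixed radial cutoff in $(x-x_j)/r_j$ that equals $1$ on $\partial^*F_j$. For $0\leq\zeta\in C_c^1(\R^n)$, the local form of \eqref{eq:rewrite} gives
\[
\int\zeta\,d\mu=\Big(1-\frac\eps2\Big)\sum_{j\geq1}\int_{\partial^*F_j}\zeta+\frac\eps2\int_{\partial^*F_0}\zeta-\sum_{j\geq1}\int_{F_j}\dv(\zeta Y_j)\,dx ,
\]
with a bounded number of nonzero terms. The perimeter terms are lower semicontinuous. The fields $Y_j$ are uniformly Lipschitz and converge uniformly, so their divergences converge weakly-$*$ in $L^\infty$ and the last sum converges. The left side tends to $0$ by \eqref{eq:locallysmall}. Hence the excess of the limit, being nonnegative, is zero.

By Lemma \ref{lemma:rigidity} the limit is a glued cluster with all radii $R_\tau$ and all degrees $\tau$. Its walls are flat, and neighboring centers are at distance $2R_\tau\cos\theta$. Each chamber contains the ball $B(x_j,R_\tau\cos\theta)$, so these balls form a full packing. The limit is thus a close-packed foam. Each of its cells is an $L^1$ limit of chambers, so $E_i$ is $(L,\gamma)$-crystalline for large $l$, a contradiction.
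\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kelvin}(iii)]
A periodic close-packed foam has mean energy $I_\tau$ by \eqref{eq:cell}. Now take any periodic foam and choose one chamber from each orbit. Let $\E^l$ consist of their translates by the periods in a cube of side $l$, and let $N_l$ be its number of chambers. Since $\sum_j\Ha(\Sigma_{ij})\leq P(E_i)<\infty$, formula \eqref{eq:rewrite} and dominated convergence show that $P_\eps(\E^l)/N_l$ tends to the mean energy. By (i), the mean energy is at least $I_\tau$.

Suppose that equality holds. By Theorem \ref{thm:crystal}, for any $L,\gamma$ all but $o(N_l)$ chambers of $\E^l$ are $(L,\gamma)$-crystalline. Each orbit makes up a fixed fraction of $\E^l$, so by periodicity every chamber of the foam is $(L,\gamma)$-crystalline.

Fix a chamber and let $L\to\infty$, $\gamma\to0$. The corresponding points $x_0$ stay bounded, and along a subsequence the full packings converge locally to a full packing. Each cell of the limit close-packed foam is an $L^1$ limit of chambers. Distinct chambers are at $L^1$ distance $2\omega_n$, so each cell is itself a chamber. Thus every chamber belongs to a close-packed foam contained in the given one. In particular, every chamber contains a ball of radius $R_\tau\cos\theta$. By the first assertion of Lemma \ref{lemma:full}, any one of these close-packed foams leaves no room for a further chamber.
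\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sticky}]
By scaling we may assume that $\rho_i\in[1,\bar\rho]$. Comparison with disjoint balls and \eqref{eq:rewrite} show that each chamber of $\overline{\E_\eps}$ has isoperimetric deficit $O(\eps)$. By Theorem \ref{thm:stability}, its $L^1$ distance from some ball $B(z_i^\eps,\rho_i)$ tends to zero. Along a subsequence, $|z_i^\eps-z_j^\eps|\to d_{ij}\in[\rho_i+\rho_j,\infty]$.

Let $G$ consist of the pairs with $d_{ij}=\rho_i+\rho_j$. This is the contact graph of a packing: take the limit of each group of balls that remain at bounded distance, and place the groups far apart. If $\delta$ is fixed small enough, $G$ satisfies \eqref{eq:graph} for small $\eps$. Propositions \ref{prop:key} and \ref{prop:recovery} then give, for the contact graph $G'$ of any packing with the same radii,
\begin{equation}\label{eq:compare}
\Phi_G^*\leq P_\eps(\overline{\E_\eps})\leq\Phi_{G'}^*+\begin{cases}o(\beta)&\text{if }n=3,\\ o(\beta^2)&\text{if all }\rho_i=1.\end{cases}
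\end{equation}
Here we used that $\beta$ is of order $\eps^2$ when $n=3$.

By \eqref{eq:Phistar} and Lemma \ref{lemma:g}(ii), $G$ maximizes the weighted number of contacts. In particular it is connected, since otherwise one component could be moved to create a further contact. So all $d_{ij}$ are finite, and (i) follows.

Let now all $\rho_i$ equal $1$. By Lemma \ref{lemma:g}, the function $g(r,s)-\omega_n\beta(r^{n-1}+s^{n-1})$ is nonpositive, vanishes on the diagonal, and has second derivatives $O(\beta)$. It is therefore $O(\beta|r-s|^2)$. Using \eqref{eq:separate}, and testing $\Phi_G$ with $r_i=R_{k_i}$, we find
\[
\Phi_G^*=\sum_iI_{k_i}+O(\beta^3)=\omega_n\Big(nN-\beta\sum_ik_i-\frac{n-1}{2n}\beta^2\sum_ik_i^2\Big)+O(\beta^3),
\]
and likewise for $G'$. The number of edges is $\frac12\sum_ik_i$ and the number of paths of length two is $\sum_i\binom{k_i}2$. So (ii) follows from \eqref{eq:compare}.
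\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Apply Proposition \ref{prop:key} with the centers $z_i$ of the limit packing, and with $\delta$ so small that its contact graph $G$ satisfies \eqref{eq:graph}. By Proposition \ref{prop:recovery}(i), $P_\eps(\overline{\E_\eps})\leq\Phi_G^*$. So \eqref{eq:key} forces $\mathbf r=\mathbf r^*$, $\overline{\E_\eps}=\F$ and $\mu=0$. The first assertion follows from Lemma \ref{lemma:rigidity}.

We now identify the limit in the two examples by means of Theorem \ref{thm:sticky}. No $n+2$ congruent balls in $\R^n$ touch pairwise. All pairs but one touch exactly when the centers form two regular simplices with a common facet. This settles the case $N=n+2$.

Consider six congruent balls in $\R^3$ (see \cite{Str26} for the contact graphs of small extremal packings). The contact graph does not contain the complete graph on five vertices. Nor does it contain the complete bipartite graph on $3+3$ vertices, because three distinct congruent spheres have at most two common points. Checking the graphs with at most three edges, we see that the complement of the contact graph has at least three edges. If it has exactly three, it is a perfect matching or a path on four vertices. In the first case all degrees in the contact graph are $4$, and there are $36$ paths of length two. In the second case the degrees are $5,5,4,4,3,3$, and there are $38$. The second graph is realized precisely by the chain of three regular tetrahedra, which is therefore the limit.

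Both limit packings can be built one ball at a time, each new ball touching earlier ones in linearly independent directions. So they are stress-free. It follows that for small $\eps$ every minimizer is a glued cluster with radii $\mathbf r^*$, whose centers are within $M\delta$ of those of a copy of the limit packing. The edge lengths $d(r_i^*,r_j^*)$ determine the simplices, and adjacent simplices lie on opposite sides of their common facet. This determines the cluster up to isometry.
\end{proof}

\section{Final remarks}\label{sec:remarks}

\begin{enumerate}[label=(\roman*)]
\item \emph{The range of $\eps$.} We have not estimated $\eps_n$. The cells $K_x$ keep their form until the caps meet at $\theta=30^\circ$, and it would be interesting to know how far they remain optimal. Nothing is claimed here about the classical Kelvin problem $\eps=1$. Foams with a prescribed liquid volume, as in \cite{Wel26}, are also a different problem.

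\item \emph{Other dimensions.} For small $\eps$, the proof of Theorem \ref{thm:kelvin}(ii) works whenever the kissing number is attained by a lattice. In any such dimension $n\geq3$ the least energy per bubble is again $I_\tau$. The plane is excluded because we use twice that a point has zero capacity on the boundary of a bubble: in step (i) of Proposition \ref{prop:isop}, and in the choice of $\zeta$ in Proposition \ref{prop:recovery}.

\item \emph{Unequal volumes for $n\geq4$.} The lower bound and Theorem \ref{thm:structure} hold in this case, but the error in Proposition \ref{prop:recovery}(ii) is too large to give a sticky-sphere limit. The difficulty may be real. Heuristically, moving a wall of radius $\sqrt\eps$ by a distance $\eps$ costs an amount of order $\eps^{(n+1)/2}$ when $n\geq4$, which is as much as a contact gains. Packings that are not stress-free could therefore be penalized at leading order.

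\item \emph{Global shape.} Theorems \ref{thm:kelvin} and \ref{thm:crystal} give the bulk energy, the order of the surface energy and the local structure of large minimizers. They do not determine the macroscopic shape, nor which stackings a finite cluster in $\R^3$ prefers. For sticky spheres the corresponding question is the sharp asymptotics of the contact number, which to our knowledge is open; see \cite{Str26}.
\end{enumerate}

\end{document}
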